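\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Hill's formula and the instability\\ of degenerate periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Hill's formula, a nondegenerate periodic trajectory of a Lagrangian system is unstable if its Morse index has the wrong parity. We extend this criterion to all isolated periodic trajectories of analytic systems, with any degeneracy and any number of degrees of freedom. The parity is replaced by the Euler characteristic of the critical point of the action. The result follows from a general theorem: an isolated fixed point of an analytic local diffeomorphism of $\R^d$ whose index differs from $1$ is the limit of a nonconstant backward orbit. In particular, Lyapunov stable isolated fixed points have index $1$, which is known to be false in the smooth category. The proof is based on a degree argument in Hardy fields. We give applications to billiards, closed geodesics and gyroscopic stabilization, and prove the existence of parabolic curves at isolated fixed points of holomorphic germs tangent to the identity in every dimension.
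\end{abstract}

\tableofcontents

\section{Introduction}

The determinant which Hill introduced in his lunar theory connects two ways of looking at a periodic trajectory $\gamma$ of a Lagrangian system: as a fixed point of the Poincar\'e map and as a critical point of the action. For a system with $m$ degrees of freedom the connection reads
\begin{equation}\label{hill}
\det(P-I)=\sigma(-1)^m\beta\det H .
\end{equation}
Here $P$ is the monodromy matrix, $H$ is the Hessian of the action, $\sigma=\pm1$ is the orientation of $\gamma$, and $\beta>0$. We refer to Bolotin and Treschev \cite{BT} for this formula and its history, and to \cite{MM} for twist maps.

The main dynamical consequence of \eqref{hill} is a restriction on the Morse index. A nondegenerate trajectory can be stable only if
\begin{equation}\label{parity}
(-1)^{\ind\gamma}=\sigma(-1)^m .
\end{equation}
For a degenerate trajectory \eqref{hill} becomes $0=0$. In \cite{BT} the degeneracy caused by symmetries is removed by reduction. Degeneracy which survives the reduction is of a different nature. It occurs at bifurcations, and it usually cannot be excluded for trajectories found by variational methods. All the multipliers may then lie on the unit circle, and stability depends on nonlinear terms of arbitrarily high order.

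We show that for analytic systems non-degeneracy is not needed. We consider both settings of \cite{BT}:
\begin{itemize}
\item[--] discrete Lagrangian systems satisfying the twist condition;
\item[--] continuous time periodic systems whose Lagrangian has a positive definite Hessian in the velocity.
\end{itemize}
A periodic trajectory is called \emph{isolated} if it is an isolated critical point of the action for the given period. Its Euler characteristic $\chi(\gamma)$ is the alternating sum of its Morse type numbers. If $\gamma$ is nondegenerate, then $\chi(\gamma)=(-1)^{\ind\gamma}$. In general $\chi(\gamma)$ can be any integer.

\begin{theorem}\label{thL}
Let $\gamma$ be an isolated periodic trajectory of an analytic Lagrangian system, discrete or continuous. If
\begin{equation}\label{crit}
\chi(\gamma)\ne\sigma(-1)^m,
\end{equation}
then another trajectory is asymptotic to $\gamma$ as time tends to $-\infty$. In particular, $\gamma$ is Lyapunov unstable.
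\end{theorem}

Hill's formula reduces this to a statement which has nothing to do with the Lagrangian structure. For a map $Y$ with an isolated zero at $0\in\R^d$, let $\deg Y$ be its local Brouwer degree. The index of an isolated fixed point $0$ of a map $f$ is $\iota(f)=\deg(\mathrm{id}-f)$. Our main result is the following.

\begin{theorem}\label{thF}
Let $f\colon(\R^d,0)\to(\R^d,0)$ be a $C^\infty$ local diffeomorphism such that
\begin{equation}\label{loj}
|f(x)-x|\ge c|x|^k
\end{equation}
near $0$ for some $c,k>0$. If $\iota(f)\ne1$, then there is a point $x\ne0$ such that $f^{-j}(x)\to0$ as $j\to+\infty$.
\end{theorem}

By the \L ojasiewicz inequality, \eqref{loj} holds at every isolated fixed point of an analytic map. Hence we obtain

\begin{corollary}\label{corI}
A Lyapunov stable isolated fixed point of an analytic local diffeomorphism has index $1$. In particular, it cannot be removed by a $C^0$-small perturbation of the map.
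\end{corollary}

For asymptotically stable points the equality $\iota=1$ is classical \cite{KZ}. For Lyapunov stable points of orientation preserving maps of the plane it was proved by Dancer and Ortega \cite{DO}. In higher dimensions it fails in the smooth category \cite{Er,BV}: for $d\ge3$ a stable isolated zero of a $C^\infty$ vector field can have any index. Thus \eqref{loj} cannot be dropped.

The usual way to prove instability in a degenerate problem is to find a ray solution of a quasihomogeneous truncation and extend it to a formal series. This method, including the use of the degree to find the ray, is developed in the book of Kozlov and Furta \cite{KF}. It requires a suitable truncation to exist. Results without such an assumption are known for equilibria. Brunella \cite{Br} showed that an isolated zero of an analytic vector field in $\R^3$ is the limit of a trajectory in the past or in the future. Yuan \cite{Yu} recently obtained asymptotic motions for Newton's equations at any critical point of an analytic potential which is not a local minimum. For holomorphic maps, orbits asymptotic to a given formal invariant curve are constructed in \cite{LRSV}. However, formal invariant curves need not exist \cite{GL}. As far as we know, Theorem~\ref{thF} and Corollary~\ref{corI} are new for diffeomorphisms in every dimension $d\ge3$.

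Our proof uses neither truncations of leading order nor resolution of singularities. We look for a non-oscillating curve, that is, one whose coordinates lie in a Hardy field. Along such a curve every quantity which tends to $+\infty$ is increasing. The key observation is that this requirement is \emph{convex in the velocity}. So finitely many requirements of this kind can be met by a continuous vector field, and the degree gives a point where this field agrees with the given one. A compactness argument then produces a solution in an abstract ordered differential field. A deep theorem of Aschenbrenner, van den Dries and van der Hoeven \cite{ADH1,ADH2}, which we use as a black box, turns it into a real solution. Finally, the variational equation along a non-oscillating curve can be solved with a loss of decay which depends only on $d$. This allows us to pass from a finite jet of $f$ to $f$ itself.

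The paper is organized as follows. In \S\,\ref{sec2} and \S\,\ref{sec3} we deduce Theorem~\ref{thL} from Theorem~\ref{thF} and give applications. In \S\,\ref{sec4} we prove an existence theorem for differential equations in Hardy fields. Theorem~\ref{thF} is proved in \S\,\ref{sec5}. In the Appendix the same method is applied to holomorphic maps tangent to the identity. It extends the existence of a parabolic curve, proved by Abate \cite{Ab} in $\C^2$, to all dimensions.

\section{Discrete case}\label{sec2}

\subsection{Hill's formula for a degenerate trajectory}

It is convenient to let the Lagrangian depend on the step. Let $M_i$, $i\in\mathbb Z/n\mathbb Z$, be $m$-dimensional manifolds, and let $\mathbf x=(x_1,\dots,x_n)$, $x_i\in M_i$, be a critical point of the action
$$
\A(\mathbf y)=\sum_{i=1}^nL_i(y_i,y_{i+1}).
$$
We fix local coordinates near each $x_i$ and assume the twist condition: the matrices $B_i=-\partial_1\partial_2L_i(x_i,x_{i+1})$ are invertible. Then the equations
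$$
\partial_2L_{i-1}(y_{i-1},y_i)+\partial_1L_i(y_i,y_{i+1})=0
$$
define local diffeomorphisms $(y_{i-1},y_i)\mapsto(y_i,y_{i+1})$. Their composition over a period is the Poincar\'e map $f$. Fixed points of $f$ near $(x_1,x_2)$ correspond bijectively to critical points of $\A$ near $\mathbf x$. The discrete Hill formula \cite[Theorem 2.1]{BT} is
\begin{equation}\label{dhill}
\det(P-I)=\frac{(-1)^m\det H}{\prod_i\det B_i},\qquad P=Df(x_1,x_2),\quad H=\A''(\mathbf x).
\end{equation}
It involves only the variational system, so the dependence of $L_i$ on $i$ plays no role. We put $\sigma=\sign\prod_i\det B_i$.

Suppose that $\mathbf x$ is isolated. The alternating sum of its type numbers equals the degree of the gradient \cite{Ro}:
$$
\chi(\mathbf x)=\deg\nabla\A .
$$
This may be taken as the definition of $\chi$. The next statement is a routine consequence of \eqref{dhill}, familiar in other forms from Morse theory.

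\begin{proposition}\label{prH}
For an isolated periodic trajectory, $\iota(f)=\sigma(-1)^m\chi(\mathbf x)$.
\end{proposition}

\begin{proof}
Replace $L_i$ by $L_i-\langle a_i,y_i\rangle$, where $(a_1,\dots,a_n)$ is a small regular value of $\nabla\A$. The critical points of the new action near $\mathbf x$ are nondegenerate, and $\chi(\mathbf x)$ is the sum of $\sign\det H$ over them. By \eqref{dhill}, the corresponding fixed points of the new Poincar\'e map are nondegenerate, with indices
$$
\sign\det(I-P)=\sigma(-1)^m\sign\det H .
$$
The sum of these indices is $\iota(f)$.
\end{proof}

If the $L_i$ are analytic, then so is $f$, and \eqref{crit} means that $\iota(f)\ne1$. Hence the discrete case of Theorem~\ref{thL} follows from Theorem~\ref{thF}.

\subsection{Some applications}

By the splitting lemma, in suitable analytic coordinates $\A-\A(\mathbf x)$ is the sum of a nondegenerate quadratic form and a function $\A_0$ on $\operatorname{Ker}H$. Therefore
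$$
\chi(\mathbf x)=(-1)^{\ind\mathbf x}\deg\nabla\A_0 .
$$

\begin{corollary}
Let $\mathbf x$ be a Lyapunov stable isolated periodic trajectory of an analytic system. Then
$$
\deg\nabla\A_0=\sigma(-1)^{m+\ind\mathbf x}.
$$
\end{corollary}

For example, let $\dim\operatorname{Ker}H=1$ and $\A_0=ay^r+\cdots$ with $a\ne0$. Then stability requires that $r$ is even and $\sign a=\sigma(-1)^{m+\ind\mathbf x}$. If $\dim\operatorname{Ker}H=2$ and the curve $\A_0=0$ has $2b$ half-branches at the origin, then $\deg\nabla\A_0=1-b$. So $\mathbf x$ is unstable whenever $b\ne0,2$, whatever its Morse index and its other multipliers are. The criterion can also be applied to any iterate of $\mathbf x$ which is isolated. This gives information when some multipliers are roots of unity.

For the billiard inside a convex hypersurface in $\R^{m+1}$ the action is the length, and $\sigma=(-1)^n$ by \cite[Proposition 2.1]{BT}. The following extends \cite[Corollary 2.6]{BT} to degenerate trajectories.

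\begin{corollary}
An isolated $n$-periodic billiard trajectory inside an analytic strictly convex hypersurface in $\R^{m+1}$ is Lyapunov unstable unless $\chi(\mathbf x)=(-1)^{m+n}$.
\end{corollary}

\section{Continuous case}\label{sec3}

\subsection{Reduction to a discrete system}

Let $\mathscr L(x,\dot x,t)$ be an analytic $\tau$-periodic Lagrangian on an $m$-dimensional manifold, with $\mathscr L_{\dot x\dot x}>0$. Let $\gamma$ be an isolated $\tau$-periodic trajectory. We put $\sigma=1$ if $\gamma$ preserves orientation and $\sigma=-1$ otherwise.

Following \cite[\S\,5.2]{BT}, take a fine partition $(t_i)$ of the period. Let $L_i(y,z)$ be the action of the trajectory close to $\gamma$ which goes from $y$ at time $t_i$ to $z$ at time $t_{i+1}$. This is an analytic discrete system, and its Poincar\'e map is analytically conjugate to that of $\gamma$. In a chart containing $\gamma([t_i,t_{i+1}])$, the matrix $(t_{i+1}-t_i)B_i$ is close to $\mathscr L_{\dot x\dot x}$. Hence the two definitions of $\sigma$ agree. The passage to broken trajectories preserves the Morse index and the type numbers, so $\chi(\gamma)$ is the Euler characteristic of the discrete trajectory. Thus the continuous case of Theorem~\ref{thL} follows from the discrete one.

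\subsection{Some applications}

A closed geodesic is called isolated if it gives an isolated fixed point of the Poincar\'e map on the unit tangent bundle. Draw small analytic hypersurfaces $M_i$ orthogonal to $\gamma$ through closely spaced points of $\gamma$, and let $L_i$ be the distance function on $M_i\times M_{i+1}$. This discrete system has $m-1$ degrees of freedom, orientation $\sigma$, and the same Poincar\'e map. Let $\chi(\gamma)$ be the Euler characteristic of its critical point. Then we obtain the degenerate version of \cite[Corollary 5.3]{BT}, a statement which goes back to Poincar\'e.

\begin{corollary}
Let $\gamma$ be an isolated closed geodesic on an $m$-dimensional analytic Riemannian manifold. If $\chi(\gamma)\ne\sigma(-1)^{m-1}$, then another geodesic is asymptotic to $\gamma$ as $t\to-\infty$, and $\gamma$ is orbitally unstable.
\end{corollary}

\begin{remark}{\rm
In the presence of a continuous symmetry periodic trajectories are usually not isolated. For a commutative symmetry group one first performs the Routh reduction \cite[\S\,6]{BT}. Theorem~\ref{thL} then applies whenever the reduced trajectory is isolated. We prove nothing about trajectories which remain non-isolated after the reduction.}
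\end{remark}

Kelvin's theorem says that a nondegenerate equilibrium of odd Morse index cannot be stabilized by gyroscopic forces. Degenerate equilibria have been studied under various assumptions on the potential and on the forces, see \cite{BN,KF}. Consider the system
\begin{equation}\label{gyro}
G(x)\ddot x=-\nabla U(x)+Q(x,\dot x),\qquad G=G^*>0,\quad Q(x,0)=0 .
\end{equation}
The term $Q$ contains the Christoffel terms and arbitrary gyroscopic or dissipative forces.

\begin{corollary}
Let system \eqref{gyro} be analytic, and let $0$ be an isolated critical point of $U$ with $\deg\nabla U\ne1$. Then the equilibrium $x=0$ is Lyapunov unstable for every $Q$.
\end{corollary}

\begin{proof}
Let $X$ be the corresponding vector field in the variables $(x,v)$, $v=\dot x$. Deforming $Q$ to $0$ and $G$ to $I$ creates no new zeros. Hence $\deg(-X)$ is the degree of $(x,v)\mapsto(-v,\nabla U(x))$, which is $\deg\nabla U$. The flow $\varphi^t$ of any vector field $X$ satisfies
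\begin{equation}\label{flow}
\varphi^\varepsilon(z)-z=\biggl(\int_0^\varepsilon D\varphi^t(z)\,dt\biggr)X(z).
\end{equation}
So for small $\varepsilon>0$ the equilibrium is an isolated fixed point of $\varphi^\varepsilon$ of index $\deg(-X)\ne1$, and Theorem~\ref{thF} applies.
\end{proof}

\section{Solutions in Hardy fields}\label{sec4}

\subsection{Hardy fields}

A \emph{Hardy field} is a field of germs at $+\infty$ of real differentiable functions which is closed under differentiation. Every germ in it has eventually constant sign. So the field is ordered, every germ is eventually monotone, and the derivative of a bounded germ tends to $0$. Every Hardy field is contained in a maximal one. It is classical that a maximal Hardy field $\HH$ is real closed, contains $\R$ and the identity germ, and contains the logarithms of its positive elements (see \cite{ADH1}). We write $\HH^\infty$ for the set of germs in $\HH$ which tend to $+\infty$.

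Tarski's elimination of quantifiers gives the following.

\medskip\noindent{\bf Transfer principle.}
A first order statement about ordered fields with parameters $a_1,\dots,a_r\in\HH$ holds in $\HH$ if and only if it holds in $\R$ with the parameters $a_1(s),\dots,a_r(s)$ for all large $s$.
\medskip

A \emph{pre-$H$-field} \cite[\S\,10.5]{ADH1} is an ordered field $K$ with a derivation and a convex valuation ring $\OO$, with maximal ideal $\mathfrak o$, such that
\begin{itemize}
\item[(a)] if $g>\OO$, then $g'>0$;
\item[(b)] if $h\in\OO$ and $0\ne g\in\mathfrak o$, then $h'\in(g'/g)\,\mathfrak o$.
\end{itemize}

\begin{theorem}[Aschenbrenner, van den Dries, van der Hoeven]\label{thADH}
Let a pre-$H$-field $K$ contain a maximal Hardy field $\HH$ as an ordered differential subfield, and let $\OO\cap\HH$ be the ring of bounded germs. Consider a finite system of polynomial equations and inequalities, with coefficients in $\HH$, in several unknowns and their derivatives. If it has a solution in $K$, then it has a solution in $\HH$.
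\end{theorem}

This combines three results. Every pre-$H$-field extends to an $H$-closed field, that is, a Liouville closed, $\omega$-free, newtonian $H$-field \cite[Chapters 10 and 14]{ADH1}. The theory of $H$-closed fields is model complete in the language of ordered valued differential fields \cite[Chapter 16]{ADH1}. Every maximal Hardy field is $H$-closed; this is the main theorem of \cite{ADH2}.

We will verify the hypothesis by means of the next lemma.

\begin{lemma}\label{lemH}
Let $K\supset\HH$ be an ordered differential field extension such that
\begin{equation}\label{mono}
g\in K,\quad \ell\in\HH^\infty,\quad g>\ell\quad\Longrightarrow\quad g'\ge0 .
\end{equation}
Then $K$, with the ring $\OO=\{g\in K:|g|<\ell\ \text{for all}\ \ell\in\HH^\infty\}$, satisfies the hypothesis of Theorem~\ref{thADH}.
\end{lemma}

\begin{proof}
The set $\HH^\infty$ is stable under $\ell\mapsto\ell/2$ and $\ell\mapsto\sqrt\ell$. Hence $\OO$ is a convex subring, and so a valuation ring. Clearly $\OO\cap\HH$ consists of the bounded germs, and $g\in\mathfrak o$ if and only if $|g|<1/\ell$ for some $\ell\in\HH^\infty$.

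If $g>\ell$, then \eqref{mono} applied to $g-\ell/2$ gives $g'\ge\ell'/2>0$. This proves (a). Let $h\in\OO$ and $0\ne g\in\mathfrak o$. Choose $\ell\in\HH^\infty$ with $|g|<\ell^{-2}$. Applying \eqref{mono} to $1/(\ell|g|)$ and to $\log\log\ell\pm h$, we get
$$
-\frac{g'}{g}\ge\frac{\ell'}{\ell},\qquad |h'|\le\frac{\ell'}{\ell\log\ell}.
$$
Thus $|h'g/g'|\le1/\log\ell$, which proves (b).
\end{proof}

\subsection{An existence theorem}

Let $\Sigma\subset\R^d$ be a compact smooth submanifold defined by polynomial equations. For an ordered field $K\supset\R$, let $\Sigma(K)\subset K^d$ be the set defined by the same equations. For a polynomial $q\in\HH[x]$, $x=(x_1,\dots,x_d)$, let $q_s$ be the real polynomial obtained by evaluating the coefficients at a large $s$.

\begin{theorem}\label{thE}
Let $p\in\HH[x]^d$ and $q\in\HH[x]$ have no common zero on $\Sigma(\HH)$. Suppose that for all large $s$ and every continuous tangent vector field $V$ on $\Sigma$ there is a point $x\in\Sigma$ such that
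$$
q_s(x)>0,\qquad q_s(x)V(x)=p_s(x).
$$
Then there is $x\in\Sigma(\HH)$ such that $q(x)>0$ and $q(x)x'=p(x)$.
\end{theorem}

This may be viewed as a counterpart, for systems, of the differential intermediate value theorem of van der Hoeven \cite{vdH} (for Hardy fields, see \cite{ADH2}).

\begin{proof}
For $g\in\HH[x]$, let $g^\partial$ be obtained by differentiating the coefficients, and put
$$
\mathcal Dg(x,v)=g^\partial(x)+\langle\nabla g(x),v\rangle .
$$
A \emph{test} is a quadruple $(g,h,\varepsilon,\ell)$ with $g,h\in\HH[x]$, $0<\varepsilon\in\HH$ and $\ell\in\HH^\infty$. A pair $(x,v)$ \emph{passes} the test if
\begin{equation}\label{test}
h(x)\ge\varepsilon,\quad g(x)\ge\ell h(x)\quad\Longrightarrow\quad
h(x)\mathcal Dg(x,v)-g(x)\mathcal Dh(x,v)>0 .
\end{equation}

\emph{Step 1. Finitely many tests.}
If $x\in\Sigma(\HH)$, then $(x,x')$ passes every test. Indeed, $\mathcal Dg(x,x')=(g(x))'$, and under the premise of \eqref{test} the germ $g(x)/h(x)$ tends to $+\infty$, so its derivative is positive. Also, $x'$ is tangent to $\Sigma$ at $x$.

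Fix a finite set of tests and evaluate all the germs which occur in \eqref{test} at a large real $s$. Let $W_s\subset T\Sigma$ be the set of real pairs which pass these tests. By the transfer principle, $W_s$ meets every fibre of $T\Sigma$. The premise of \eqref{test} is a closed condition on $x$. The conclusion is a strict inequality which is affine in $v$. Hence $W_s$ is open and has convex fibres. A partition of unity gives a continuous vector field $V$ whose graph lies in $W_s$.

By the hypothesis, $W_s$ contains a pair with $q_s(x)>0$ and $q_s(x)v=p_s(x)$. This holds for all large $s$. Using the transfer principle again, we find a pair $(x,v)$ over $\HH$ which passes the given tests and satisfies
\begin{equation}\label{sys}
x\in\Sigma,\qquad q(x)>0,\qquad q(x)v=p(x).
\end{equation}

\emph{Step 2. All tests.}
By the compactness theorem of first order logic, there are an ordered field $\HH^*\supset\HH$ and a pair $(x^*,v^*)$ over $\HH^*$ which satisfies \eqref{sys} and passes all tests. The tests $(2s\pm x_i,1,1,s)$, where $s$ is now the identity germ, give $|v_i^*|<2$. The coordinates of $x^*$ are bounded by a real number because $\Sigma$ is compact.

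Let $\mathcal R\subset\HH^*$ be the convex hull of $\HH$. This is a valuation ring. Its maximal ideal consists of the elements smaller in modulus than every positive element of $\HH$. The residue field $\widehat K$ is an ordered extension of $\HH$, and every positive element of $\widehat K$ exceeds some positive element of $\HH$.

Let $(u,w)$ be the image of $(x^*,v^*)$ in $\widehat K^{2d}$. Then $u\in\Sigma(\widehat K)$, $q(u)\ge0$ and $q(u)w=p(u)$. Since $\HH$ is real closed, $p$ and $q$ have no common zero on $\Sigma$ in any ordered extension of $\HH$. Hence $q(u)>0$, and the coordinates of $w$ lie in the field $K=\HH(u)$. Moreover, for all $g,h\in\HH[x]$ and $\ell\in\HH^\infty$,
\begin{equation}\label{test2}
h(u)>0,\quad g(u)>\ell h(u)\quad\Longrightarrow\quad
h(u)\mathcal Dg(u,w)-g(u)\mathcal Dh(u,w)\ge0 .
\end{equation}
Indeed, the premise implies that $x^*$ satisfies the premise of \eqref{test} for some $\varepsilon$.

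\emph{Step 3. The derivation.}
Suppose that $g(u)=0$. Apply \eqref{test2} to the polynomials $2s+ag$ and $1$, where $a\in\HH$. We get $2+a\,\mathcal Dg(u,w)\ge0$ for all $a\in\HH$, and therefore $\mathcal Dg(u,w)=0$. So the formula
$$
(g(u))'=\mathcal Dg(u,w)
$$
defines a derivation from $\HH[u]$ to $K$. It extends to a derivation of $K$ which agrees with that of $\HH$, and $u'=w$. Now \eqref{test2} is exactly \eqref{mono}. By Lemma~\ref{lemH} and Theorem~\ref{thADH}, the system $x\in\Sigma$, $q(x)>0$, $q(x)x'=p(x)$ has a solution in $\HH$.
\end{proof}

\subsection{Two consequences}

\begin{proposition}\label{prV}
Let $Y$ be a polynomial vector field on $\R^d$, $d\ge1$, with an isolated zero at $0$ and $\deg Y\ne1$. Then the equation $u'=Y(u)$ has a nonzero solution which tends to $0$ as $t\to+\infty$ and whose coordinates lie in a Hardy field.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the unit sphere, and put
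$$
q(y)=-s\langle y,Y(y/s)\rangle,\qquad p(y)=Y(y/s)-\langle y,Y(y/s)\rangle y .
$$
A common zero of $p$ and $q$ would be a zero of $Y(y/s)$, so there is none on $\Sigma(\HH)$.

Let $s$ be large and let $V$ be a continuous tangent field on $\Sigma$. The field $y/s-V(y)$ points outwards, so it has degree $1$. Since $\deg Y\ne1$, the linear homotopy between this field and $Y(y/s)$ vanishes somewhere on $\Sigma$. At that point $Y(y/s)=\lambda(V(y)-y/s)$ with $\lambda>0$. Then $q_s(y)=\lambda$ and $p_s(y)=\lambda V(y)$.

Theorem~\ref{thE} gives $y\in\Sigma(\HH)$ with $q(y)>0$ and $q(y)y'=p(y)$. The germ $x=y/s$ satisfies
$$
x'=\kappa Y(x),\qquad \kappa=\frac1{s\,q(y)}>0 .
$$
Introduce a new time by $dt=\kappa\,ds$. Then $u(t)=x(s(t))$ is a solution of $u'=Y(u)$. It cannot reach the equilibrium in finite time, so $t\to+\infty$ as $s\to+\infty$. The germs $h(s(t))$, $h\in\HH$, form a Hardy field because $d/dt=\kappa^{-1}d/ds$.
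\end{proof}

The second consequence is a version of Perron's unitary triangularization in which the new coefficients stay in the Hardy field. It also follows from the known factorization of linear differential operators over $\HH[\ii]$, see \cite{ADH1,ADH2}.

\begin{proposition}\label{prT}
For every $d\times d$ matrix $A$ over $\HH[\ii]$ there is a unitary matrix $T$ over $\HH[\ii]$ such that $T^{-1}(AT-T')$ is upper triangular.
\end{proposition}

\begin{proof}
Let $\Sigma\cong\C P^{d-1}$ be the manifold of Hermitian projectors $\Pi$ of rank one in $\C^d$. The system $\eta'=A\eta$ induces on $\Sigma$ the tangent field
$$
p(\Pi)=A\Pi+\Pi A^*-\operatorname{tr}(A\Pi+\Pi A^*)\,\Pi .
$$
The Euler characteristic of $\Sigma$ is nonzero, so $p_s-V$ has a zero for every continuous tangent field $V$. Theorem~\ref{thE} with $q=1$ gives $\Pi\in\Sigma(\HH)$ with $\Pi'=p(\Pi)$.

Normalizing a nonzero column of $\Pi$, write $\Pi=ee^*$ with a unit vector $e$ over $\HH[\ii]$. Then
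$$
(I-\Pi)e'=(I-\Pi)\Pi'e=(I-\Pi)Ae,
$$
so $Ae-e'$ is a multiple of $e$. Complete $e$ to a unitary matrix $T_1$ by the Gram--Schmidt process. The first column of $T_1^{-1}(AT_1-T_1')$ vanishes below the diagonal, and we conclude by induction on $d$.
\end{proof}

\section{Proof of Theorem \ref{thF}}\label{sec5}

\subsection{Linear difference equations}

For a sequence $\eta=(\eta_j)_{j\ge J}$ we put $\|\eta\|_a=\sup_j j^a|\eta_j|$. The important point in the next lemma is that the loss $2d$ does not depend on $A$.

\begin{lemma}\label{lemL}
Let $A(t)$ be a bounded $d\times d$ matrix over $\HH[\ii]$, and let $A_j$ be the transition matrix of the system $\eta'=A\eta$ from time $j$ to time $j+1$. Let $a>0$. Then for all large $J$ the equation
\begin{equation}\label{lin}
\eta_{j+1}=A_j\eta_j+h_j,\qquad j\ge J,\quad \|h\|_{a+2d}<\infty,
\end{equation}
has a solution $\eta=\mathcal Kh$, linear in $h$, such that $\|\eta\|_a\le C\|h\|_{a+2d}$. The constant $C$ does not depend on $J$.
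\end{lemma}

\begin{proof}
Put $\eta_j=T(j)\xi_j$, with $T$ from Proposition~\ref{prT}. This does not change the norms. The matrix $T^{-1}(AT-T')$ is bounded because $T'\to0$. So we may assume that $A$ is upper triangular. Then the $A_j$ are upper triangular and uniformly bounded.

Let $b$ be a diagonal entry of $A$ and let $\nu>0$. Consider the scalar equation
$$
\xi_{j+1}=\exp\biggl(\int_j^{j+1}b\,dt\biggr)\xi_j+g_j,\qquad \|g\|_{\nu+2}<\infty .
$$
For $z_j=j^\nu\xi_j$ it becomes
$$
z_{j+1}=\alpha_jz_j+\tilde g_j,\qquad
|\alpha_j|=\exp\int_j^{j+1}\Bigl(\re b+\frac\nu t\Bigr)dt,\qquad
\sum_j|\tilde g_j|\le C\|g\|_{\nu+2}.
$$
The germ $\re b+\nu/t$ lies in $\HH$. Hence for large $J$ either $|\alpha_j|\le1$ for all $j\ge J$, or $|\alpha_j|\ge1$ for all $j\ge J$. In the first case we take the solution with $z_J=0$. In the second case we take
$$
z_j=-\sum_{l\ge j}(\alpha_j\cdots\alpha_l)^{-1}\tilde g_l .
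$$
In both cases $\|\xi\|_\nu\le C\|g\|_{\nu+2}$.

Now solve \eqref{lin} row by row, starting from the last one, with $\nu=a+2d-2,\ a+2d-4,\dots,a$. At each step the components already found are included in $g$.
\end{proof}

If the $A_j$ and $h$ are real, we obtain a real solution by taking the real part.

\subsection{Normal form and the index}\label{ssNF}

If $Df(0)$ has an eigenvalue of modulus greater than $1$, the required orbit lies on the unstable manifold. So we assume that all eigenvalues have modulus at most $1$. We may also assume that $k\ge2$ is an integer. Put
$$
N=k(4d+3).
$$
Let $S$ be the semisimple part of $Df(0)$. We use Takens' normal form \cite{Ta}: after a polynomial change of coordinates,
\begin{equation}\label{nf}
f=g+O(|x|^{N+1}),\qquad g=S\circ\varphi^1 .
\end{equation}
Here $\varphi^t$ is the flow of a polynomial vector field $X$ such that $X(0)=0$, the matrix $DX(0)$ is nilpotent, and $X(Sx)=SX(x)$.

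Let us recall the argument. The map $f$ acts as an automorphism of the algebra $\R[x]/\mathfrak m^{N+1}$, where $\mathfrak m=(x_1,\dots,x_d)$. Its semisimple and unipotent parts are commuting automorphisms. The semisimple part preserves a complement of $\mathfrak m^2$ in $\mathfrak m$, so it is linear in suitable coordinates. The logarithm of the unipotent part is a nilpotent derivation commuting with it, and this derivation defines $X$.

The change of coordinates preserves the index and the exponent $k$ in \eqref{loj}. Since $N\ge k$, the map $g$ also satisfies \eqref{loj} with some $c>0$, and $\iota(g)=\iota(f)$.

Let $E=\operatorname{Ker}(S-I)$ and $E'=(S-I)\R^d$, and write $x=(y,z)\in E\oplus E'$. The field $X$ is tangent to $E$, so $g(E)\subset E$. Therefore
$$
x-g(x)=\bigl(\Gamma(y,z),\,\Lambda(y,z)z\bigr),\qquad
\Gamma(y,0)=y-\varphi^1(y),\qquad \Lambda(0,0)=I-Df(0)|_{E'} .
$$
All real eigenvalues of $Df(0)|_{E'}$ are less than $1$, so $\det\Lambda(0,0)>0$. In particular, $E\ne\{0\}$, for otherwise $\iota(f)=1$. The maps $(\Gamma(y,\lambda z),\Lambda(\lambda y,\lambda z)z)$, $0\le\lambda\le1$, have no zeros in a fixed punctured neighbourhood of $0$. Hence $\iota(f)=\deg(\mathrm{id}-\varphi^1|_E)$.

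Now apply \eqref{flow} on $E$ with $\varepsilon=1$. At the origin the matrix in \eqref{flow} is unipotent. It follows that
\begin{equation}\label{degX}
\deg(-X|_E)=\iota(f)\ne1,\qquad |X(y)|\ge c|y|^k\quad\text{for small }y\in E .
\end{equation}

\subsection{An approximate orbit}\label{ssA}

By Proposition~\ref{prV} and \eqref{degX}, there is a nonzero solution $u(t)\in E$ of
$$
u'=-X(u),\qquad u(t)\to0\quad\text{as }t\to+\infty,
$$
with coordinates in a maximal Hardy field, which we again denote by $\HH$.

\begin{lemma}\label{lemD}
For large $t$ we have $t^{-d-1}\le|u(t)|\le Ct^{-1/k}$.
\end{lemma}

\begin{proof}
Each coordinate of $u$ tends to $0$ monotonically. So $r=\sum_i|u_i|$ satisfies
$$
r'=-\sum_i|u_i'|\le-c\,r^k
$$
by \eqref{degX}. This gives $r=O(t^{-1/(k-1)})$, and the upper bound follows.

Suppose that the lower bound fails. Since $|u|\in\HH$, we then have $|u|<t^{-d-1}$ for all large $t$. Let $Z=DX(0)$. Then $\|e^{tZ}\|=O(t^{d-1})$ and $u'+Zu=O(r^2)$. Hence $e^{tZ}u(t)\to0$, and
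$$
u(t)=-\int_t^\infty e^{(s-t)Z}\bigl(u'(s)+Zu(s)\bigr)\,ds .
$$
Since $r$ is decreasing, we obtain
$$
r(t)\le C\,r(t)\int_t^\infty s^{d-1}s^{-d-1}\,ds=\frac{C\,r(t)}{t}.
$$
This is impossible for large $t$.
\end{proof}

Since $Su=u$, we have $g^{-1}(u(j))=u(j+1)$, and $DX(u(t))$ commutes with $S$. Let $\log S$ be a complex logarithm of $S$ which is a polynomial in $S$. Then the real matrix
$$
A_j=Dg^{-1}(u(j))=S^{-1}D\varphi^{-1}(u(j))
$$
is the transition matrix from time $j$ to time $j+1$ of the system
$$
\eta'=-\bigl(\log S+DX(u(t))\bigr)\eta .
$$
Its coefficients are bounded and lie in $\HH[\ii]$, because $X$ is polynomial. So Lemma~\ref{lemL} applies.

\subsection{The asymptotic orbit}\label{ssO}

We look for an orbit of $f^{-1}$ in the form $x_j=u(j)+\eta_j$, $j\ge J$. The equation for $\eta$ is
$$
\eta_{j+1}=A_j\eta_j+R_j(\eta_j),\qquad
R_j(\xi)=f^{-1}(u(j)+\xi)-u(j+1)-A_j\xi .
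$$
The maps $f^{-1}$ and $g^{-1}$ have the same $N$-jet at $0$. By Lemma~\ref{lemD} and the choice of $N$,
$$
|R_j(0)|\le Cj^{-4d-3},\qquad \|DR_j(\xi)\|\le C\bigl(j^{-4d-3}+|\xi|\bigr).
$$
Take $a=2d+2$ and write $R(\eta)=(R_j(\eta_j))_{j\ge J}$. On the ball $\|\eta\|_a\le1$ we have
$$
\|R(\eta)\|_{a+2d}\le\frac CJ,\qquad
\|R(\eta)-R(\tilde\eta)\|_{a+2d}\le\frac CJ\,\|\eta-\tilde\eta\|_a .
$$
By Lemma~\ref{lemL}, for large $J$ the map $\eta\mapsto\re\mathcal KR(\eta)$ is a contraction of this ball. Its fixed point gives a sequence with $x_{j+1}=f^{-1}(x_j)$ and $x_j\to0$. Finally,
$$
|\eta_j|\le j^{-2d-2}<j^{-d-1}\le|u(j)|,
$$
so $x_j\ne0$. Theorem~\ref{thF} is proved. \qed

\appendix
\section{Appendix: parabolic curves}

Let $f\colon(\C^d,0)\to(\C^d,0)$ be a holomorphic germ with $Df(0)=I$ and an isolated fixed point at $0$. A \emph{parabolic curve} is an injective holomorphic image of a simply connected plane domain which is mapped into itself by $f$, has $0$ on its boundary, and is attracted to $0$. For $d=1$ these are the Leau--Fatou petals. For $d=2$ their existence was proved by Abate \cite{Ab}. For $d\ge3$ it is known under additional assumptions, such as the presence of a nondegenerate characteristic direction (\'Ecalle, Hakim \cite{Ha}); see also \cite{LRSV}. The examples of Abate and Tovena \cite{AT} show that the method of point blow-ups used for $d=2$ cannot work in general.

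\begin{theorem}
For every $d$, the germ $f$ has a parabolic curve. More precisely, there is an injective holomorphic map $x$ from a half-strip $\{\re\zeta>J_0,\ |\im\zeta|<1/2\}$ to $\C^d\setminus\{0\}$ such that $f(x(\zeta))=x(\zeta+1)$ and $x(\zeta)\to0$ as $\re\zeta\to+\infty$.
\end{theorem}

\begin{proof}
Let $k\ge2$ be an integer as in \eqref{loj}, and put $a=2d+k+1$ and $N=k(a+2d+1)$. As in \S\,\ref{ssNF}, we have $f=\varphi^1+O(|x|^{N+1})$, where $\varphi^t$ is the flow of a holomorphic polynomial field $X$ with $c|x|^k\le|X(x)|\le C|x|^2$. The degree of $X$ as a field on $\R^{2d}$ is its multiplicity, which is greater than $1$. Proposition~\ref{prV} gives a nonzero solution $u(t)\to0$ of $u'=X(u)$ with coordinates in $\HH[\ii]$. As in Lemma~\ref{lemD}, $|u|\le Ct^{-1/k}$. The inequality $|u'|\le C|u|^2$ gives $|u|\ge c/t$, and hence $|u'|\ge ct^{-k}$.

Using the flow in complex time, extend $u$ to $\Omega_J=\{\re\zeta>J,\ |\im\zeta|<1\}$, where $J$ is a large integer. The same bounds hold there with $t=\re\zeta$. Let $\Phi(\zeta_1,\zeta_0)$ be the transition matrix of the variational equation $\eta'=DX(u)\eta$. It tends to $I$ as $\re\zeta_0\to+\infty$ with $|\zeta_1-\zeta_0|$ bounded. For holomorphic functions on $\Omega_J$ put $\|\eta\|_a=\sup(\re\zeta)^a|\eta(\zeta)|$. We claim that the equation
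\begin{equation}\label{hol}
\eta(\zeta+1)=\Phi(\zeta+1,\zeta)\eta(\zeta)+h(\zeta)
\end{equation}
has a holomorphic solution, linear in $h$, with $\|\eta\|_a\le C\|h\|_{a+2d}$, uniformly in $J$.

Let $\Delta=\{0<\re z<2,\ |\im z|<1\}$. For $z\in\Delta$, conjugate by the matrices $\Phi(j+z,j)$ and apply Lemma~\ref{lemL}. This gives a solution $\eta_j(z)$ of \eqref{hol} along the sequence $\zeta=j+z$, $j\ge J$. It is holomorphic in $z$ and satisfies the required bound. It remains to glue these solutions.

Let $\mathcal E$ be the finite-dimensional space of solutions of the variational equation on $\Omega_J$ with finite norm $\|\cdot\|_a$. For $0<\re z<1$, the sequence $\eta_j(z+1)-\eta_{j+1}(z)$ solves the homogeneous equation. Therefore
$$
\eta_j(z+1)-\eta_{j+1}(z)=b_z(j+1+z),
$$
where $b_z\in\mathcal E$ is holomorphic in $z$ and $\|b_z\|_a\le C\|h\|_{a+2d}$.

Let $\psi$ be a smooth function of $\re z\in[0,1]$ which equals $0$ near $0$ and $1$ near $1$. The formulae $\tilde e_z=(\psi-1)b_z$ and $\tilde e_{z+1}=\psi b_z$, for $0<\re z<1$, define a smooth map $\tilde e\colon\Delta\to\mathcal E$ vanishing near $\re z=1$. It satisfies $\tilde e_{z+1}-\tilde e_z=b_z$, and $\partial\tilde e/\partial\bar z$ is bounded and $1$-periodic. The Cauchy--Green integral in the variable $\exp(2\pi\ii z)$, which ranges over a fixed annulus, gives a bounded periodic $\mathcal E$-valued function with the same $\bar z$-derivative. Subtracting it from $\tilde e$, we get a holomorphic map $e\colon\Delta\to\mathcal E$ with
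$$
e_{z+1}-e_z=b_z,\qquad \|e_z\|_a\le C\|h\|_{a+2d}.
$$
Then $\eta(j+z)=\eta_j(z)-e_z(j+z)$ is well defined on $\Omega_J$ and solves \eqref{hol}. The claim is proved.

The equation $f(u+\eta)(\zeta)=(u+\eta)(\zeta+1)$ has the form \eqref{hol} with $h=R_\zeta(\eta(\zeta))$, where
$$
|R_\zeta(0)|\le Ct^{-a-2d-1},\qquad \|DR_\zeta(\xi)\|\le C\bigl(t^{-a-2d-1}+|\xi|\bigr),\qquad t=\re\zeta .
$$
Since $a\ge2d+1$, the contraction argument of \S\,\ref{ssO} gives a holomorphic solution with $\|\eta\|_a\le1$. Put $x=u+\eta$. Then $x\to0$, and $x\ne0$ because $|u|\ge c/t$.

For $|\im\zeta|<1/2$ the Cauchy estimate gives $\eta'=O(t^{-a})=o(|u'(t)|)$. Also $u'(\zeta)=\Phi(\zeta,t)u'(t)$, and $u'(t)/|u'(t)|$ tends to a unit vector $v$, since its coordinates are bounded germs in $\HH[\ii]$. Hence the derivative of the function $v^*x(\zeta)$ has positive real part for large $\re\zeta$. A half-strip is convex, so this function is injective there, and so is $x$.
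\end{proof}

\end{document}
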